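\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator*{\E}{\mathbb E}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\T}{\mathsf T}
\newcommand{\qcc}{\mathsf{QMA}^{\mathrm{cc}}}
\newcommand{\qdt}{\mathsf{QMA}^{\mathrm{dt}}}
\newcommand{\Pacc}{\Pi_{\mathrm{acc}}}
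\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{\bf Lifting quantum proofs\\ from queries to communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a query-to-communication lifting theorem for $\mathsf{QMA}$.
There is a $4\times4$ gadget $g$ such that, for every partial Boolean function
$f$ on $n$ bits, the quantum Merlin--Arthur communication complexity of
$f\circ g^n$ and the quantum Merlin--Arthur query complexity of $f$ are
polynomially related, up to a factor $\log n$.
Thus every strong lower bound on quantum proofs in the query model carries over
to communication, however it was obtained.

The theorem follows from a general simulation for the smallest eigenvalue of a
Hamiltonian that is split between two players. The simulation uses low-degree
square roots of positive semidefinite functions, a tool from lower bounds on
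semidefinite programs, to compress a superposition over the players' inputs into
a short quantum proof. As an application, we give a partial matrix of approximate
rank $n^{O(1)}$ that requires $n^{\Omega(1)}$ qubits of communication even with a
quantum proof.
\end{abstract}

\tableofcontents

\section{Introduction}

One of the strongest things one can say about a model of computation is that it
cannot improve on a single canonical algorithm. Lee, Raghavendra, and Steurer
\cite{LRS15} proved a statement of this kind for semidefinite programs: on
constraint satisfaction problems, relaxations of polynomial size are no better
than the sum-of-squares hierarchy. Their main theorem compares the positive
semidefinite (psd) rank of a pattern matrix with the sum-of-squares degree of the
function that generates it. Nearly exponential bounds for constraint satisfaction
\cite{KL26} and exponential bounds for matching \cite{Ope26} have since been
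obtained.

This theorem is also a statement about quantum computation. Psd rank measures the
quantum communication needed to compute a matrix in expectation \cite{FMPTW12},
and sum-of-squares degree measures the quantum queries needed to compute a
function in expectation \cite{KLW15}. It is therefore a \emph{lifting theorem},
and its authors suggested that the method might have further uses in
communication complexity. Lifting theorems are known for deterministic
\cite{RM99,GPW18}, nondeterministic \cite{GLMWZ16}, and randomized \cite{GPW20}
protocols. For bounded-error quantum protocols, particular lower bound techniques
have been lifted, notably approximate degree \cite{She11} and some versions of the
adversary method \cite{ABK21}.

We consider quantum protocols that are assisted by an untrusted quantum proof, a
model introduced by Raz and Shpilka \cite{RS04}. The lower bounds that we know
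for it \cite{RS04,Kla11,BJK26} begin by discarding the proof. One reduces the
error, substitutes the maximally mixed state, and studies the resulting low-rank
matrix of exponentially small acceptance probabilities. In this way Bun, Juvekar,
and King \cite{BJK26} transfer bounds proved by the polynomial method from queries
to communication. The approach cannot transfer query complexity itself, because
some problems with a suitable low-rank matrix have no short proofs.

Here we keep the proof, and show that an arbitrary protocol for a composed
function can be turned into a query verifier for the outer function. To our
knowledge, no such theorem was known for $\mathsf{QMA}$ with any gadget. Ours holds
with a gadget of constant size.

\paragraph{Organization.}
The rest of this section states the results. Section~\ref{sec:overview} fixes
notation and outlines the argument. Section~\ref{sec:spectral} proves the
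simulation theorem for Hamiltonians, using a factorization that is established in
Section~\ref{sec:roots}. Section~\ref{sec:lifting} deduces the lifting theorem.
Section~\ref{sec:rank} separates quantum proofs from approximate rank.

\subsection{Quantum proofs in two models}

Let $f$ be a partial Boolean function on $\{0,1\}^n$. A \emph{$(w,q)$-verifier}
for $f$ is a quantum algorithm that receives a $w$-qubit state and makes $q$
queries to the input $z$. If $f(z)=1$, some state must be accepted with
probability at least $2/3$. If $f(z)=0$, every state must be accepted with
probability at most $1/3$. The minimum of $w+q$ is denoted $\qdt(f)$.

In a \emph{$(w,c)$-protocol} for a partial function $F(x,y)$, Alice knows $x$, Bob
knows $y$, and they receive a $w$-qubit state, which may be divided between them.
They share no other entanglement. They exchange $c$ qubits and then accept or
reject, subject to the same two conditions. The minimum of $w+c$ is denoted
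$\qcc(F)$. Local computation is unrestricted in both models, and we always take
$w,q,c\ge1$ and $n\ge2$.

Our gadget is the function $g\colon\Z_4\times\Z_4\to\{0,1\}$ given by
\[
g(x,y)=\begin{cases}0&\text{if }y-x\in\{0,1\},\\ 1&\text{if }y-x\in\{2,3\}.\end{cases}
\]
Up to relabeling, this is the smallest pattern matrix gadget of Sherstov
\cite{She11} and the versatile gadget of G\"o\"os and Pitassi \cite{GP18}. For
$x,y\in\Z_4^n$ we write $g^n(x,y)=(g(x_1,y_1),\dots,g(x_n,y_n))$.

\begin{theorem}[Lifting for $\mathsf{QMA}$]\label{thm:main}
Let $f$ be a partial Boolean function on $\{0,1\}^n$. If $f\circ g^n$ has a
$(w,c)$-protocol, then $f$ has a verifier that uses $O(w^3c^3\log n)$ qubits of
proof and $O(w^3c^4)$ queries. The implied constants are universal.
\end{theorem}

The converse is the simulation of Buhrman, Cleve, and Wigderson \cite{BCW98}.
Alice runs the verifier. For each query she sends the index $i$ together with
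$x_i$, Bob applies the phase and returns both, and she erases $x_i$. This costs
$O(\log n)$ qubits per query.

\begin{corollary}\label{cor:main}
For every partial Boolean function $f$ on $\{0,1\}^n$,
\[
\Omega\Big(\big(\qdt(f)/\log n\big)^{1/7}\Big)\le\qcc(f\circ g^n)\le O\big(\qdt(f)\log n\big).
\]
\end{corollary}

So this simulation is the best possible protocol up to a polynomial. In
particular, one may assume that the proof depends only on $g^n(x,y)$. The
corollary holds for any gadget of constant size that contains $g$ as a submatrix,
such as inner product on three bits, or indexing or disjointness on four bits.

\begin{remark}
Theorem~\ref{thm:main} loses a polynomial factor, and we do not know the optimal
exponent. It always produces a quantum proof, so it does not give a lifting
theorem for classical proofs with a quantum verifier.
\end{remark}

\subsection{Quantum proofs and approximate rank}

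Corollary~\ref{cor:main} can be applied to any known query bound. For example,
Aaronson, Kothari, Kretschmer, and Thaler \cite{AKKT20} showed that a
$(w,q)$-verifier accepting strings of Hamming weight at least $2k$ and rejecting
those of weight at most $k$ must have $w=\Omega(k)$ or $q=\Omega(\sqrt{n/k})$.
With $k=n^{1/3}$, the composed problem has $\qcc\ge n^{\Omega(1)}$.

The next application is out of reach for arguments that discard the proof. Say
that a matrix with all entries in $[0,1]$ \emph{approximates} a partial function
$F$ if it is within $1/3$ of $F$ wherever $F$ is defined.

\begin{theorem}\label{thm:rank}
For infinitely many $n$ there is a partial function $F$ on $\Z_4^n\times\Z_4^n$
such that both $F$ and $1-F$ are approximated by matrices whose rank and psd rank
are $n^{O(1)}$, and yet
\[
\qcc(F)\ge\Omega(n^{1/41}).
\]
\end{theorem}

Approximate rank was separated from randomized communication in \cite{CMS20}, and
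from quantum communication in \cite{ABT19,SdW19}. Those results concern a total
function and protocols without a proof. Theorem~\ref{thm:rank} uses a partial
function, but the gap persists in the presence of a quantum proof. The outer
function is a variant of one that Ambainis and Belovs \cite{AB23} used to separate
polynomial degree from quantum query complexity.

\subsection{Smallest eigenvalues of two-party Hamiltonians}

We now state the result behind Theorem~\ref{thm:main}. Let $\cA,\cS,\cB$ be
finite-dimensional Hilbert spaces. A \emph{two-party Hamiltonian} is a family of
operators on $\cA\otimes\cS\otimes\cB$ of the form
\[
H(x,y)=\tfrac12\big(H_A(x)\otimes I_\cB+I_\cA\otimes H_B(y)\big),
\qquad 0\preceq H_A(x),H_B(y)\preceq I,
\]
where $x,y\in\Z_4^n$. A vector-valued function $\Phi$ has \emph{length at most $N$}
if
\begin{equation}\label{eq:length}
\Phi(x,y)=\sum_{k=1}^N a_k(x)\otimes\xi_k\otimes b_k(y)
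\end{equation}
for vectors $a_k(x)\in\cA$, $\xi_k\in\cS$, $b_k(y)\in\cB$ of norm at most one.
If a query algorithm with oracle $z$ rejects each unit vector $\phi$ of its input
space with probability $\ip{\phi,R_z\phi}$, we call $R_z$ its \emph{rejection
operator}.

\begin{theorem}[Lifting the smallest eigenvalue]\label{thm:spectral}
Let $H$ be a two-party Hamiltonian and let $\Phi$ have length at most $N$. For an
integer $s\ge1$, put $K=64s^3$ and $\eta=15N^22^{-s}$. There is a $K$-query
algorithm with an input space $\cW$ of dimension at most $N^2(8sn)^{3K}\dim\cS$
whose rejection operator has the following properties for every $z\in\{0,1\}^n$.
\begin{enumerate}
\item If $H(x,y)\succeq\lambda I$ whenever $g^n(x,y)=z$, then $R_z\succeq\lambda I$.
\item There are a distribution $\mu_z$ on $\{(x,y):g^n(x,y)=z\}$ and a vector
$\phi\in\cW$ such that
\[
\|\phi\|\ge\Big(\E_{\mu_z}\|\Phi\|^2\Big)^{1/2}-\eta,
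\qquad
\ip{\phi,R_z\phi}^{1/2}\le\Big(\E_{\mu_z}\ip{\Phi,H\Phi}\Big)^{1/2}+\eta.
\]
\end{enumerate}
\end{theorem}

The first property has no error term. The error in the second is exponentially
small in $s$, so the theorem remains useful when $\Phi$ has exponentially large
length and exponentially small norm.

\section{Proof overview and setup}\label{sec:overview}

\subsection{Preliminaries}

All Hilbert spaces are complex and finite-dimensional. We write $\|\cdot\|$ for the
Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, and $\log$ for
the natural logarithm. A query is the unitary
$\ket{i,\beta}\mapsto(-1)^{\beta z_i}\ket{i,\beta}$, where $\beta\in\{0,1\}$.

In both models, parallel repetition followed by a threshold vote turns any constant
gap between completeness and soundness into any desired constant error. This
multiplies the costs by a constant, and it is sound against entangled proofs
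\cite{KSV02}.

\paragraph{Fourier analysis.}
Let $G=\Z_m^n$ with $m\ge2$. Functions on $G$ carry the $L^2$ norm of the uniform
measure. A vector- or operator-valued function has an expansion
$F=\sum_{\alpha\in G}\widehat F(\alpha)\chi_\alpha$, where
$\chi_\alpha(\theta)=\exp(2\pi\mathrm i\,\alpha\cdot\theta/m)$. We put
$|\alpha|=|\supp\alpha|$. The \emph{degree} of $F$ is the largest $|\alpha|$ with
$\widehat F(\alpha)\ne0$. At most $(mn)^K$ frequencies satisfy $|\alpha|\le K$.

Our noise operator is
\[
\T F(\theta)=\E_{h\in\{0,1\}^n}F(\theta+h).
\]
Let $\nu_j$ be the law of a sum of $j$ independent copies of $h$, so that
$\T^jF(\theta)=\sum_e\nu_j(e)F(\theta+e)$. The operator $\T$ multiplies
$\widehat F(\alpha)$ by a scalar of modulus $\prod_i|\cos(\pi\alpha_i/m)|$. Since
$\sin^2(\pi\alpha_i/m)\ge4/m^2$ when $\alpha_i\ne0$,
\begin{equation}\label{eq:decay}
\|\widehat{\T F}(\alpha)\|_F^2\le\exp(-4|\alpha|/m^2)\,\|\widehat F(\alpha)\|_F^2 .
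\end{equation}

\subsection{Superposed inputs, low-degree squares, and translations}

The usual way to simulate a protocol on input $z$ is to run it on a random pair
$(x,y)$ with $g^n(x,y)=z$. A proof obstructs this, because it may depend on all of
$(x,y)$. It might contain a hash of $x$ that Alice checks, for example. A fixed
proof can then be accepted on only a $2^{-w}$ fraction of the pairs.

We ask the prover to supply the pair $(x,y)$ as well, in superposition and entangled
with its proof. This is sound provided that the pair is consistent with $z$.
However, the superposition occupies $\Omega(n)$ qubits, and checking consistency
appears to take many queries. Three steps remove these difficulties.

\paragraph{Proofs of small length.}
Let $M(x,y)$ be the acceptance operator of the protocol. The columns of $M(x,y)^t$,
for $t=O(w)$, are concentrated on proofs that are likely to be accepted. This is the
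observation underlying the error reduction of Marriott and Watrous \cite{MW05}.
Unlike a top eigenvector of $M(x,y)$, these columns have length $2^{O(wc)}$ in the
sense of \eqref{eq:length}. The same is true of their history states \cite{KSV02},
which have low energy for a two-party Hamiltonian. Passing to a Hamiltonian matters
because each of its two terms involves only one player's input.

\paragraph{Low-degree square roots.}
We generate $x$ as a noisy function of a hidden point $\theta\in\Z_m^n$, and $y$ as a
noisy function of $\theta+\frac m2z$. The noise has bounded range, so $g^n(x,y)=z$
holds with certainty. Given $\theta$, Alice's part of the superposition is determined
up to an isometry by a Gram matrix, which is a noisy psd function of $\theta$.

As in \cite{LRS15}, we want to write this function as a low-degree square. We need
exponentially small error, and obtain it from a decomposition of Kothari and Lin
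\cite{KL26}. After both players' parts are replaced by these square roots, the
superposition is nearly a low-degree function of $\theta$ with values in a small
space. It therefore fits into few qubits.

\paragraph{Changing the point of view.}
Given such a function, the verifier can test Alice's term without any queries: her
isometry and her input are both generated from $\theta$. To test Bob's term, it first
translates $\theta$ by $\frac m2z$. The translation multiplies $\chi_\alpha$ by
$(-1)^{\alpha\cdot z}$, so on functions of degree $K$ it costs only $K$ queries.

Consistency with $z$ never has to be checked. Whatever the prover sends, the two
isometries interpret it as a superposition over consistent pairs.

\section{Smallest eigenvalues and query algorithms}\label{sec:spectral}

In this section we prove Theorem~\ref{thm:spectral}. The analytic input is the
following statement, proved in Section~\ref{sec:roots}. It says that a noisy psd
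function has a square root that is itself nearly a noisy function.

\begin{theorem}[Noisy square roots]\label{thm:roots}
Let $P\colon G\to\C^{N\times N}$ satisfy $0\preceq P(\theta)\preceq I$ for all
$\theta$, and let $s\ge1$. There are a Hilbert space $\cK$, depending only on
$N,n,s$, and linear maps $F(\theta),F^\circ(\theta)\colon\C^N\to\cK$ such that for
all $\theta\in G$,
\[
F(\theta)^\dagger F(\theta)=\T^sP(\theta),\qquad
\|F^\circ(\theta)\|\le2,\qquad
\|F(\theta)-\T F^\circ(\theta)\|\le2^{-s}.
\]
\end{theorem}

\subsection{Analysis of the verifier}

\paragraph{The input distribution.}
Set $m=8s$ and $G=\Z_m^n$, so that $K=m^2s$. Put $E=\{0,\dots,s\}^n$ and $\nu=\nu_s$.
Define $X,Y\colon G\to\Z_4^n$ coordinatewise by
\[
X(\theta)_i=\lfloor\theta_i/(2s)\rfloor,\qquad Y(\theta)_i=\lfloor(\theta_i+s)/(2s)\rfloor\pmod4 .
\]
We abbreviate $\theta^z=\theta+4sz$. For all $\theta\in G$ and $e,e'\in E$,
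\begin{equation}\label{eq:valid}
g^n\big(X(\theta+e),\,Y(\theta^z+e')\big)=z .
\end{equation}
Indeed, the numerators in coordinate $i$ differ by $4sz_i+(s+e'_i-e_i)$. The first
summand increases the quotient by $2z_i$. The second lies in $[0,2s]$ and increases
it by $0$ or $1$. Let $\mu_z$ be the law of the pair in \eqref{eq:valid} when
$\theta$ is uniform and $e,e'\sim\nu$ are independent.

\paragraph{Two isometries.}
Using \eqref{eq:length}, define
\[
a(x)=N^{-1/2}\sum_ka_k(x)\bra k,\qquad
b(y)=N^{-1/2}\sum_kb_k(y)\bra k,\qquad
\xi=N^{-1/2}\sum_k\ket k\otimes\xi_k\otimes\ket k .
\]
All three have norm at most one, and $\Phi(x,y)=N^{3/2}(a(x)\otimes I\otimes b(y))\xi$.

Apply Theorem~\ref{thm:roots} to $P(\theta)=a(X(\theta))^\dagger a(X(\theta))$, and call
the result $\cK_A,F_A,F_A^\circ$. The map
\[
\tilde a(\theta)=\sum_{e\in E}\sqrt{\nu(e)}\,\ket e\otimes a(X(\theta+e))\colon\ \C^N\to\C^E\otimes\cA
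\]
satisfies
$\tilde a(\theta)^\dagger\tilde a(\theta)=\T^sP(\theta)=F_A(\theta)^\dagger F_A(\theta)$.
Hence $F_A(\theta)v\mapsto\tilde a(\theta)v$ is a well-defined isometry on the range of
$F_A(\theta)$.

We may assume $\dim\cA\ge\dim\cK_A$. Otherwise, add to $\cA$ a tensor factor on which
$H$ acts as the identity and in which $\Phi$ is a fixed unit vector. The isometry then
extends to an isometry
\[
J_A(\theta)\colon\cK_A\to\C^E\otimes\cA\qquad\text{with}\qquad J_A(\theta)F_A(\theta)=\tilde a(\theta).
\]
Pull Alice's term back to $\cK_A\otimes\cS$ by setting
\[
\widetilde H_A(\theta)=(J_A(\theta)\otimes I)^\dagger
\Big(\sum_{e\in E}\ket e\bra e\otimes H_A(X(\theta+e))\Big)(J_A(\theta)\otimes I).
\]
Define $\cK_B,F_B,F_B^\circ,J_B,\widetilde H_B$ in the same way from $b$, $Y$, and $H_B$.
None of these objects depends on $z$, and
$0\preceq\widetilde H_A,\widetilde H_B\preceq I$.

Write $J=J_A(\theta)\otimes I_\cS\otimes J_B(\theta^z)$, and omit identity factors from the
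notation. Since $J_A$ and $J_B$ are isometries,
\begin{equation}\label{eq:pullback}
\tfrac12\big(\widetilde H_A(\theta)+\widetilde H_B(\theta^z)\big)
=J^\dagger\Big(\bigoplus_{e,e'\in E}H\big(X(\theta+e),Y(\theta^z+e')\big)\Big)J .
\end{equation}
Let $\cL$ be the space of functions $G\to\cK_A\otimes\cS\otimes\cK_B$, and let
$\mathbf R_z$ act on $\cL$ as pointwise multiplication by \eqref{eq:pullback}. Then
$0\preceq\mathbf R_z\preceq I$.

\paragraph{The space of proofs.}
Let $\cK_A'\subseteq\cK_A$ be the span of the ranges of
$\widehat{\T F_A^\circ}(\alpha)$ over all $|\alpha|\le K$, and define $\cK_B'$
likewise. Each has dimension at most $N(mn)^K$. Set
\[
\cW=\{\phi\in\cL:\ \deg\phi\le K,\ \ \phi(\theta)\in\cK_A'\otimes\cS\otimes\cK_B'\text{ for all }\theta\}.
\]
This space does not depend on $z$, and $\dim\cW\le N^2(mn)^{3K}\dim\cS$.

\begin{lemma}\label{lem:algorithm}
There is a $K$-query algorithm with input space $\cW$ whose rejection operator $R_z$
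is the compression of $\mathbf R_z$ to $\cW$.
\end{lemma}

\begin{proof}
Let $(S_z\phi)(\theta)=\phi(\theta^z)$. Since $8s=m$, this is a unitary involution on
$\cL$, and it multiplies $\widehat\phi(\alpha)$ by $(-1)^{\alpha\cdot z}$. In particular
it preserves $\cW$. On $\cW$ it can be applied with $K$ queries: in the Fourier basis,
compute the list of at most $K$ indices $i$ with $\alpha_i$ odd, query each of them,
and uncompute the list.

Let $\mathbf H_A$ and $\mathbf H_B$ denote multiplication by $\widetilde H_A(\theta)$
and $\widetilde H_B(\theta)$. The algorithm tosses a fair coin. On heads it performs
the measurement $\{\mathbf H_A,I-\mathbf H_A\}$. On tails it applies $S_z$ and performs
the measurement $\{\mathbf H_B,I-\mathbf H_B\}$. In either case it rejects on the first
outcome. The measurements do not depend on $z$, and $S_z\mathbf H_BS_z$ is
multiplication by $\widetilde H_B(\theta^z)$. So a unit vector $\phi\in\cW$ is rejected
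with probability $\ip{\phi,\mathbf R_z\phi}$.
\end{proof}

The honest proof is a truncation of the function
\[
\phi_z(\theta)=\big(F_A(\theta)\otimes I\otimes F_B(\theta^z)\big)\xi .
\]
The next lemma, proved in Section~\ref{sec:truncation}, controls the error.

\begin{lemma}[Degree reduction]\label{lem:truncation}
For every $z$, the distance from $\phi_z$ to $\cW$ is at most $15\sqrt N\,2^{-s}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
Use the algorithm of Lemma~\ref{lem:algorithm}. Suppose $H(x,y)\succeq\lambda I$ whenever
$g^n(x,y)=z$. By \eqref{eq:valid}, this applies to every block on the right of
\eqref{eq:pullback}. Hence $\mathbf R_z\succeq\lambda I$, and the same holds for its
compression. This is the first property.

For the second, the definitions of $J_A$ and $J_B$ give
\[
N^{3/2}J\phi_z(\theta)=\bigoplus_{e,e'}\sqrt{\nu(e)\nu(e')}\ \Phi\big(X(\theta+e),Y(\theta^z+e')\big).
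\]
Averaging over $\theta$ and using \eqref{eq:pullback}, we obtain
\[
N^3\|\phi_z\|^2=\E_{\mu_z}\|\Phi\|^2,\qquad
N^3\|\mathbf R_z^{1/2}\phi_z\|^2=\E_{\mu_z}\ip{\Phi,H\Phi}.
\]
Let $\phi$ be the orthogonal projection of $N^{3/2}\phi_z$ onto $\cW$. By
Lemma~\ref{lem:truncation}, $\|\phi-N^{3/2}\phi_z\|\le\eta$. Both claimed inequalities now
follow from the triangle inequality and $\|\mathbf R_z^{1/2}\|\le1$.
\end{proof}

\subsection{Degree reduction}\label{sec:truncation}

The two factors of $\phi_z$ are evaluated at perfectly correlated points, so $L^2$ bounds on
their Fourier tails do not directly bound the tail of the product. We show instead that the
product retains a constant fraction of the noise.

\begin{lemma}\label{lem:product}
Let $U,V$ be operator-valued functions on $G$ with $\|U(\theta)\|,\|V(\theta)\|\le2$, and let
$\|\xi\|\le1$. Then $\psi(\theta)=(\T U(\theta)\otimes I\otimes\T V(\theta))\xi$ satisfies
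\[
\sum_{|\alpha|>K}\|\widehat\psi(\alpha)\|^2\le16\exp(-2K/m^2).
\]
\end{lemma}

\begin{proof}
Let $h,h'\in\{0,1\}^n$ be independent and uniform, and put $d=h'-h$. Define
$\psi_d(\theta)=(U(\theta)\otimes I\otimes V(\theta+d))\xi$, so that $\|\psi_d(\theta)\|\le4$
and $\psi(\theta)=\E_{h,h'}\psi_d(\theta+h)$. Then
\[
\widehat\psi(\alpha)=\E_d\big[\gamma_d(\alpha)\,\widehat{\psi_d}(\alpha)\big],
\qquad\text{where }\gamma_d(\alpha)=\E[\chi_\alpha(h)\mid d].
\]
Given $d$, the coordinates of $h$ are independent. The bit $h_i$ is uniform if $d_i=0$, which
happens with probability $1/2$, and is determined otherwise. Therefore
\[
\E_d|\gamma_d(\alpha)|^2=\prod_i\frac{1+\cos^2(\pi\alpha_i/m)}2\le(1-2/m^2)^{|\alpha|}.
\]
By Cauchy--Schwarz,
$\|\widehat\psi(\alpha)\|^2\le\exp(-2|\alpha|/m^2)\,\E_d\|\widehat{\psi_d}(\alpha)\|^2$.
Sum over $|\alpha|>K$ and apply Parseval's identity to each $\psi_d$.
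\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:truncation}]
Put $\psi(\theta)=(\T F_A^\circ(\theta)\otimes I\otimes\T F_B^\circ(\theta^z))\xi$. We have
$\|F_B(\theta)\|\le1$ and $\|\T F_A^\circ(\theta)\|\le2$. Replacing one factor at a time,
Theorem~\ref{thm:roots} gives
\begin{equation}\label{eq:err1}
\|\phi_z-\psi\|\le3\cdot2^{-s}.
\end{equation}

Let $\Pi_{\deg}$ project onto the functions of degree at most $K$. Since $\T$ commutes with
translations and $K=m^2s$, Lemma~\ref{lem:product} gives
\begin{equation}\label{eq:err2}
\|(I-\Pi_{\deg})\psi\|\le4\exp(-s).
\end{equation}

Let $\Pi_A'$ and $\Pi_B'$ project onto $\cK_A'$ and $\cK_B'$. The operator $I-\Pi'_A$ annihilates
the Fourier coefficients of $\T F_A^\circ$ with $|\alpha|\le K$. Since
$\|F_A^\circ(\theta)\|_F^2\le4N$, inequality \eqref{eq:decay} yields
\[
\E_\theta\|(I-\Pi_A')\,\T F_A^\circ(\theta)\|_F^2\le4N\exp(-4s).
\]
The same holds for Bob. In each case the other tensor factor has operator norm at most $2$ at
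every point, so
\begin{equation}\label{eq:err3}
\|(I-\Pi_A')\psi\|+\|(I-\Pi_B')\psi\|\le8\sqrt N\exp(-2s).
\end{equation}
The three projectors $\Pi_{\deg},\Pi_A',\Pi_B'$ commute, and their product is the projector onto
$\cW$. Thus the distance from $\phi_z$ to $\cW$ is at most the sum of \eqref{eq:err1},
\eqref{eq:err2}, and \eqref{eq:err3}, which is at most $15\sqrt N\,2^{-s}$.
\end{proof}

\section{Square roots of noisy psd functions}\label{sec:roots}

We now prove Theorem~\ref{thm:roots}. The recursion, in which one repeatedly splits off the square
of a mean and keeps the variance, is due to Kothari and Lin \cite[Section~1.2]{KL26}, who use it on
the Boolean cube. We give the proof because we need noise of bounded range and a conclusion that
holds at every point.

\begin{lemma}\label{lem:variance}
If $Q$ is a random matrix with $0\preceq Q\preceq\beta I$, then
$0\preceq\E Q^2-(\E Q)^2\preceq\frac{\beta^2}4I$.
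\end{lemma}

\begin{proof}
The middle expression equals $\E(Q-\E Q)^2$, which is psd. It also equals
$\E(Q-\frac\beta2I)^2-(\E Q-\frac\beta2I)^2$, and $\|Q-\frac\beta2I\|\le\frac\beta2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:roots}]
Put $P_0=P$. For $i=1,\dots,s$, define pointwise
\[
Q_i=P_{i-1}^{1/2},\qquad P_i=\T(Q_i^2)-(\T Q_i)^2 .
\]
By Lemma~\ref{lem:variance} and induction, $0\preceq P_i\preceq4^{-i}I$ and $\|Q_i\|\le2^{1-i}$
everywhere. Apply $\T^{s-i}$ to the identity $\T P_{i-1}=(\T Q_i)^2+P_i$ and sum over $i$. The sum
telescopes to
\begin{equation}\label{eq:telescope}
\T^sP=\sum_{i=1}^s\T^{s-i}\big((\T Q_i)^2\big)+P_s .
\end{equation}
Let $\cK$ consist of one copy of $\C^N$ for each pair $(i,e)$ with $1\le i\le s$ and
$e\in\{0,\dots,s\}^n$, together with one final copy. Define
\begin{align*}
F^\circ(\theta)v&=\Big(\bigoplus_{i,e}\sqrt{\nu_{s-i}(e)}\;Q_i(\theta+e)v\Big)\oplus0,\\
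F(\theta)v&=\Big(\bigoplus_{i,e}\sqrt{\nu_{s-i}(e)}\;(\T Q_i)(\theta+e)v\Big)\oplus P_s(\theta)^{1/2}v .
\end{align*}
Then $F^\dagger F$ is the right side of \eqref{eq:telescope}. Next,
$\|F^\circ(\theta)\|^2\le\sum_{i\ge1}4^{1-i}\le4$. Finally, $F$ and $\T F^\circ$ differ only in the
last block, which has norm at most $2^{-s}$.
\end{proof}

\section{The lifting theorem}\label{sec:lifting}

To apply Theorem~\ref{thm:spectral}, we convert a protocol into a two-party Hamiltonian and exhibit
low-energy vectors of small length. The conversion is Kitaev's clock construction \cite{KSV02}. A
reduction in the same spirit underlies the complete problem of Raz and Shpilka \cite{RS04}.

\subsection{From protocols to Hamiltonians}

Fix $\e=2^{-15}$. After increasing $w$ and $c$ by constant factors, we may assume that the protocol
has error at most $\e$ and has the following standard form \cite{Yao93}. It acts on
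$\cA\otimes\cC\otimes\cB$, where $\cC=\C^2$ is the channel, and applies $U=U_c\cdots U_1$. For odd
$j$, the unitary $U_j$ acts on $\cA\otimes\cC$ and depends only on $x$. For even $j$, it acts on
$\cC\otimes\cB$ and depends only on $y$.

The legal initial states form the range of a projector $\Pi=\Pi_A\otimes\ket0\bra0\otimes\Pi_B$ of
rank $2^w$, which does not depend on the inputs. The accepting projector is $\Pacc=\ket1\bra1$ on
$\cC$. We regard
\[
M(x,y)=\Pi U^\dagger\Pacc U\Pi
\]
as an operator on the range of $\Pi$. It has norm at least $1-\e$ on $1$-inputs and at most $\e$ on
$0$-inputs.

Add a clock register, so that a vector is a tuple $v=(v_0,\dots,v_c)$, and write
$d_j=v_j-U_jv_{j-1}$. Define $H_A(x)$ and $H_B(y)$ by their quadratic forms:
\begin{align*}
\ip{v,H_Av}&=\frac14\sum_{j\text{ odd}}\|d_j\|^2
+\frac1{2c}\Big(\|(I-\Pi_A\otimes\ket0\bra0)v_0\|^2+\|(I-\Pacc)v_c\|^2\Big),\\
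\ip{v,H_Bv}&=\frac14\sum_{j\text{ even}}\|d_j\|^2+\frac1{2c}\|(I-\Pi_B)v_0\|^2 .
\end{align*}
In each line the terms of the sum involve disjoint pairs of clock values, so the sum contributes at
most $\frac12\|v\|^2$. The remaining terms also contribute at most $\frac12\|v\|^2$. Hence
$0\preceq H_A,H_B\preceq I$.

Let $\cS$ consist of the channel, the clock, and a reference register of dimension $2^w$ on which
both operators act trivially. Then $H=\frac12(H_A+H_B)$ is a two-party Hamiltonian. Put
\[
\Delta=\frac1{288c^2}.
\]

\begin{lemma}[Soundness]\label{lem:sound}
If $(x,y)$ is a $0$-input, then $H(x,y)\succeq\Delta I$.
\end{lemma}

\begin{proof}
We may ignore the reference register. Since $\Pi$ is the product of the commuting projectors
$\Pi_A\otimes\ket0\bra0$ and $\Pi_B$,
\[
\ip{v,Hv}\ge\frac18\sum_{j=1}^c\|d_j\|^2+\frac1{4c}\Big(\|(I-\Pi)v_0\|^2+\|(I-\Pacc)v_c\|^2\Big).
\]
Let $\delta=\sum_j\|d_j\|+\|(I-\Pi)v_0\|+\|(I-\Pacc)v_c\|$. By Cauchy--Schwarz,
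$\delta^2\le(8c+4c+4c)\ip{v,Hv}$.

We have $\|v_c-U\Pi v_0\|\le\sum_j\|d_j\|+\|(I-\Pi)v_0\|$, and so $\|(I-\Pacc)U\Pi v_0\|\le\delta$.
On a $0$-input, $\|\Pacc U\Pi v_0\|\le\frac12\|\Pi v_0\|$. Together these give $\|\Pi v_0\|\le2\delta$.
Consequently $\|v_j\|\le3\delta$ for every $j$, and
\[
\|v\|^2\le9(c+1)\delta^2\le288c^2\ip{v,Hv}.\qedhere
\]
\end{proof}

For completeness we use the following elementary estimate, which will be needed again in
Section~\ref{sec:rank}.

\begin{lemma}\label{lem:power}
Let $0<\e\le\frac12$ and $t=\lceil(w+\log(1/\e))/\e\rceil$. If $0\preceq M\preceq I$ acts on a space of
dimension $2^w$, then
\[
\Tr\big(M^{2t}(I-M)\big)\le2\e\Tr M^{2t}+\tfrac\e2(1-\e)^{2t}.
\]
\end{lemma}

\begin{proof}
The eigenvalues that are at least $1-2\e$ contribute at most $2\e\Tr M^{2t}$. The others contribute at
most
\[
2^w(1-2\e)^{2t}\le2^w\exp(-2\e t)(1-\e)^{2t}\le\e^2(1-\e)^{2t}.\qedhere
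\]
\end{proof}

\begin{lemma}[Completeness]\label{lem:complete}
Let $t=O(w)$ be as in Lemma~\ref{lem:power}. There is a function $\Phi$ of length $2^{O(wc)}$ such that
on every $1$-input,
\[
\|\Phi\|\ge2^{-t}\qquad\text{and}\qquad\ip{\Phi,H\Phi}\le216\,\e\Delta\,\|\Phi\|^2 .
\]
\end{lemma}

\begin{proof}
For $u$ in the range of $\Pi$, let $\mathrm{hist}(u)=(u,U_1u,U_2U_1u,\dots,Uu)$. This vector has squared
norm $(c+1)\|u\|^2$ and energy $\frac1{4c}\ip{u,(I-M)u}$. Choose an orthonormal basis $u_1,\dots,u_{2^w}$
of the range of $\Pi$ that consists of product vectors and does not depend on the inputs. Using the
reference register, set
\[
\Phi(x,y)=\sum_{r=1}^{2^w}\ket r\otimes\mathrm{hist}\big(M(x,y)^tu_r\big).
\]
On a $1$-input, $\Tr M^{2t}\ge(1-\e)^{2t}$. Hence $\|\Phi\|^2=(c+1)\Tr M^{2t}\ge4^{-t}$, and
Lemma~\ref{lem:power} gives
\[
\ip{\Phi,H\Phi}=\frac1{4c}\Tr\big(M^{2t}(I-M)\big)\le\frac{3\e}{4c}\Tr M^{2t}
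\le\frac{3\e}{4c^2}\|\Phi\|^2=216\,\e\Delta\,\|\Phi\|^2 .
\]

We bound the length by the usual expansion over channel histories \cite{Yao93,Kre95}. Each of the
operators $U_j,U_j^\dagger,\Pi,\Pacc$ has the form
\[
\sum_{\sigma,\tau\in\{0,1\}}A^{\sigma\tau}(x)\otimes\ket\sigma\bra\tau\otimes B^{\sigma\tau}(y)
\]
with $\|A^{\sigma\tau}(x)\|,\|B^{\sigma\tau}(y)\|\le1$. It therefore maps a term
$a(x)\otimes\ket\tau\otimes b(y)$ whose factors have norm at most one to a sum of two such terms. Each of
the $2^w(c+1)$ components of $\Phi$ is obtained from some $u_r$ by applying at most $t(2c+3)+c$ of these
operators. So $\Phi$ has length at most $2^w(c+1)2^{t(2c+3)+c}$.
\end{proof}

\subsection{Proof of the main theorem}

The remaining ingredient is a standard form of gap amplification \cite{BBHT98,MW05,NWZ09}.

\begin{lemma}\label{lem:amplify}
Let $0<\Delta\le1$, and consider a $K$-query algorithm with input space $\cW$ and rejection operator
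$R_z$. There is an algorithm with the same input space and $O(K/\sqrt\Delta)$ queries that has the
following properties. If $R_z\succeq\Delta I$, it rejects every state with probability at least $1/4$.
If $\phi$ is a unit vector with $\ip{\phi,R_z\phi}\le\Delta/64$, it rejects $\phi$ with probability at
most $1/8$.
\end{lemma}

\begin{proof}
Use a coin toss to replace $R_z$ by $R_z/2$, and write the resulting algorithm as a unitary $V$ followed
by a projective measurement. Let $\Pi_0$ project onto $\cW$ with all ancillas in their initial state. Let
$\Pi_1$ be the rejecting projector conjugated by $V$, so that the compression of $\Pi_1$ to the range of
$\Pi_0$ is $R_z/2$. Put $L=\lceil\Delta^{-1/2}\rceil$. The new algorithm picks $\ell\in\{0,\dots,L-1\}$
uniformly, applies $((2\Pi_0-I)(I-2\Pi_1))^\ell$, and rejects if a measurement of $\Pi_1$ succeeds.

By Jordan's lemma, the vectors of an orthonormal eigenbasis of $R_z/2$ lie in mutually orthogonal
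subspaces, of dimension at most two, that are invariant under both projectors. So the new rejection
operator has the same eigenvectors. An eigenvalue $\sin^2\vartheta$, with $0\le\vartheta\le\pi/4$, is
replaced by
\[
p(\vartheta)=\frac1L\sum_{\ell=0}^{L-1}\sin^2((2\ell+1)\vartheta)
=\frac12-\frac{\sin(4L\vartheta)}{4L\sin(2\vartheta)},
\]
with $p(0)=0$. If $\sin^2\vartheta\ge\Delta/2$, then $\sin(2\vartheta)\ge\sqrt\Delta$ and
$p(\vartheta)\ge1/4$. In all cases $p(\vartheta)\le4L^2\sin^2\vartheta\le(16/\Delta)\sin^2\vartheta$, so the
new rejection operator is at most $(8/\Delta)R_z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $wc\ge n$, the verifier can read all of $z$. So assume $wc<n$. Take the Hamiltonian $H$ constructed
above and the function $\Phi$ of Lemma~\ref{lem:complete}, which has length $N=2^{O(wc)}$. Choose
$s=O(wc)$ such that
\[
\eta=15N^22^{-s}\le\sqrt{\e\Delta}\,2^{-t},
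\]
and apply Theorem~\ref{thm:spectral}. We obtain an algorithm with $K=O(w^3c^3)$ queries and
$\log\dim\cW=O(w^3c^3\log n)$.

If $f(z)=0$, every pair with $g^n(x,y)=z$ is a $0$-input. Lemma~\ref{lem:sound} and the first part of
Theorem~\ref{thm:spectral} give $R_z\succeq\Delta I$.

If $f(z)=1$, then $\mu_z$ is supported on $1$-inputs. Put $\sigma=(\E_{\mu_z}\|\Phi\|^2)^{1/2}$. By
Lemma~\ref{lem:complete}, $\sigma\ge2^{-t}$, and so $\eta\le\sqrt{\e\Delta}\,\sigma$. The second part of
Theorem~\ref{thm:spectral} provides $\phi\in\cW$ with
\[
\|\phi\|\ge0.9\,\sigma,\qquad
\ip{\phi,R_z\phi}^{1/2}\le(\sqrt{216}+1)\sqrt{\e\Delta}\,\sigma\le16\sqrt{\e\Delta}\,\sigma .
\]
Hence $\ip{\phi,R_z\phi}\le512\,\e\Delta\|\phi\|^2=(\Delta/64)\|\phi\|^2$.

Lemma~\ref{lem:amplify} now gives completeness $7/8$ and soundness $3/4$ with $O(Kc)=O(w^3c^4)$ queries.
We encode $\cW$ in $\lceil\log_2\dim\cW\rceil$ qubits, and let the verifier begin by measuring whether the
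proof lies in $\cW$ and rejecting if it does not. A constant number of parallel repetitions completes the
proof.
\end{proof}

\section{Separation from approximate rank}\label{sec:rank}

We now prove Theorem~\ref{thm:rank}. By Theorem~\ref{thm:main}, it is enough to work in the query model.

\subsection{A query lower bound}

We use the tripartite systems of Ambainis and Belovs \cite{AB23}. Let $k\ge2$, and let $Q$ be the least
power of two with $Q\ge k^{12}$. Split $3k$ indices into three classes $I_1,I_2,I_3$ of size $k$. For
$u\in\Z_Q^{3k}$, let $\kappa(u)$ be the number of satisfied equations in the system
\[
u_i+u_j+u_l=r_{ijl},\qquad(i,j,l)\in I_1\times I_2\times I_3 .
\]
As observed in \cite{AB23}, the right sides can be chosen so that $\kappa(u)<4k$ for all $u$. Indeed, for
random right sides a given set of $4k$ equations has a solution with probability at most $Q^{3k-4k}$, and
there are fewer than $k^{12k}$ such sets. Fix such a choice, and define
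\[
f(u)=\begin{cases}1&\text{if }\kappa(u)=0,\\0&\text{if }\kappa(u)\ge k.\end{cases}
\]
Writing each $u_i$ in binary makes $f$ a partial function of $n=3k\log_2Q=\Theta(k\log k)$ bits.

\begin{theorem}\label{thm:query}
Every $(w,q)$-verifier for $f$ satisfies $wq^2=\Omega(\sqrt k)$.
\end{theorem}

The proof again replaces an arbitrary family of proofs by one of low degree. It then transports that family
to the $0$-inputs, using an isometry from \cite{AB23} and a hybrid argument in the Fourier basis in the style
of \cite{Zha19}.

\begin{proof}
We may assume that the error is at most $\e=1/100$. Write the verifier as $V_qO\cdots V_1OV_0$, where $O$ is
the query and the $V_j$ do not depend on $u$. Degrees refer to the group $\Z_Q^{3k}$. For each basis state of
the query register, $O$ multiplies by a function of a single variable, which we call the \emph{addressed}
variable. So the acceptance operator $M(u)$ on the proof space has degree at most $2q$.

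\paragraph{A low-degree proof.}
Let $t=O(w)$ be as in Lemma~\ref{lem:power}. A uniform $u$ is a $1$-input with probability at least
$1-k^3/Q\ge1/2$, so $\E_u\Tr M^{2t}\ge\frac12(1-\e)^{2t}$. Lemma~\ref{lem:power} then gives
\[
\E_u\Tr M^{2t+1}\ge(1-3\e)\E_u\Tr M^{2t}.
\]
Regard the matrix $M(u)^t$ as a vector $\Psi(u)$ on the proof register and a reference register, scaled by a
constant so that $\E_u\|\Psi(u)\|^2=1$. Put $\Psi_0=V_0(\Psi\otimes\ket0)$ and $\Psi_j=V_jO\Psi_{j-1}$. These
are unit vectors in $L^2$ of degree at most $d=2qt+q$, and
\begin{equation}\label{eq:accepts}
\|\Pacc\Psi_q\|^2\ge1-3\e,
\end{equation}
where $\Pacc$ now denotes the verifier's accepting projector.

\paragraph{Planted inputs.}
Let $\pi$ be a partition of the indices into $k$ triples from $I_1\times I_2\times I_3$. Let $D_\pi$ be the set
of solutions of the corresponding $k$ equations, with the uniform measure. Every point of $D_\pi$ is a
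$0$-input. Let $\rho$ denote restriction of functions to $D_\pi$.

Call a set of indices \emph{sparse} if it meets each triple of $\pi$ at most once. Let $\Gamma$ project onto the
span of the characters $\chi_\alpha$ with sparse support. These characters remain orthonormal on $D_\pi$. To see
this, note that $\chi_{\alpha-\alpha'}$ has mean zero on $D_\pi$ unless $\alpha-\alpha'$ is constant on every
triple. If both supports are sparse, $\alpha-\alpha'$ vanishes somewhere on each triple, so this forces
$\alpha=\alpha'$. Thus $\rho$ is an isometry on the range of $\Gamma$.

Put $\Theta_0=\rho\Gamma\Psi_0$ and $\Theta_j=V_jO\Theta_{j-1}$. Since $\rho$ and $\Gamma$ act only on the
dependence on $u$, each $\Theta_0(u)$ is $V_0$ applied to an unnormalized proof with fresh ancillas. Also
$\|\Theta_0\|\le1$. Soundness therefore gives
\begin{equation}\label{eq:rejects}
\|\Pacc\Theta_q\|^2\le\e .
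\end{equation}

\paragraph{Comparing the two runs.}
Let $\Gamma'\preceq\Gamma$ project onto the span of the vectors $\chi_\alpha\otimes\ket b$, where $\ket b$ is a
computational basis state, for which $\supp\alpha$ together with the index of the addressed variable is sparse.
A query changes $\alpha$ only at that index, so it preserves the range of $\Gamma'$. The operator
$O\rho\Gamma-\rho\Gamma O$ therefore vanishes on this range, and it has norm at most $2$. The unitaries $V_j$
commute with $\rho\Gamma$, so by induction
\[
\|\Theta_q-\rho\Gamma\Psi_q\|\le2\sum_{j=0}^{q-1}\|(I-\Gamma')\Psi_j\| .
\]
Moreover, $\|\Pacc\rho\Gamma\Psi_q\|=\|\Pacc\Gamma\Psi_q\|\ge\|\Pacc\Psi_q\|-\|(I-\Gamma)\Psi_q\|$. Combining these
with \eqref{eq:accepts} and \eqref{eq:rejects},
\[
\sqrt{1-3\e}-\sqrt\e\le\|(I-\Gamma)\Psi_q\|+2\sum_{j=0}^{q-1}\|(I-\Gamma')\Psi_j\| .
\]

Now choose $\pi$ uniformly at random. Two given indices share a triple with probability at most $1/k$, so a set
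of at most $d+1$ indices fails to be sparse with probability at most $d^2/k$. The vectors $\Psi_j$ do not depend
on $\pi$, and $\Gamma,\Gamma'$ are diagonal in the basis $\chi_\alpha\otimes\ket b$. Hence each norm on the right
has expectation at most $d/\sqrt k$. We conclude that $(2q+1)d=\Omega(\sqrt k)$. Since $d=O(wq)$, the theorem
follows.
\end{proof}

\subsection{The composed function}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Let $F=f\circ g^n$. If $F$ has a $(w,c)$-protocol, then Theorems~\ref{thm:main} and~\ref{thm:query} give
\[
w^9c^{11}\log n=\Omega(\sqrt k)=\Omega\big(\sqrt{n/\log n}\big).
\]
Hence $w+c=\Omega(n^{1/41})$.

For the upper bounds, consider the matrix
\[
Z(x,y)=1-\frac{\kappa(g^n(x,y))}{4k}.
\]
Its entries lie in $[0,1]$. They equal $1$ on $1$-inputs and are at most $3/4$ on $0$-inputs. The indicator of a
single equation depends on $3\log_2Q$ coordinates of $x$, so as a matrix it has at most $Q^6$ distinct rows. Thus
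$Z$ has rank at most $1+k^3Q^6=n^{O(1)}$.

With powers taken entrywise, $(Z^2)^2$ approximates $F$ and $(1-Z^8)^2$ approximates $1-F$. Each is the entrywise
square of a real matrix of rank $n^{O(1)}$, so each has rank $n^{O(1)}$. The identity
$\ip{a,b}^2=\Tr(aa^{\top}bb^{\top})$ gives the same bound on their psd rank.
\end{proof}

\begin{thebibliography}{GLMWZ16}
\small

\bibitem[AB23]{AB23}
A.~Ambainis and A.~Belovs.
An exponential separation between quantum query complexity and the polynomial degree.
In \emph{CCC}, 2023. arXiv:2301.09218.

\bibitem[ABK21]{ABK21}
A.~Anshu, S.~Ben-David, and S.~Kundu.
On query-to-communication lifting for adversary bounds.
In \emph{CCC}, 2021. arXiv:2012.03415.

\bibitem[ABT19]{ABT19}
A.~Anshu, N.~G. Boddu, and D.~Touchette.
Quantum log-approximate-rank conjecture is also false.
In \emph{FOCS}, 2019.

\bibitem[AKKT20]{AKKT20}
S.~Aaronson, R.~Kothari, W.~Kretschmer, and J.~Thaler.
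Quantum lower bounds for approximate counting via Laurent polynomials.
In \emph{CCC}, 2020.

\bibitem[BBHT98]{BBHT98}
M.~Boyer, G.~Brassard, P.~H{\o}yer, and A.~Tapp.
Tight bounds on quantum searching.
\emph{Fortschritte der Physik}, 46, 1998.

\bibitem[BCW98]{BCW98}
H.~Buhrman, R.~Cleve, and A.~Wigderson.
Quantum vs.\ classical communication and computation.
In \emph{STOC}, 1998.

\bibitem[BJK26]{BJK26}
M.~Bun, M.~Juvekar, and S.~King.
QMA lower bounds for batch verification via approximate degree.
arXiv:2607.08888, 2026.

\bibitem[CMS20]{CMS20}
A.~Chattopadhyay, N.~S. Mande, and S.~Sherif.
The log-approximate-rank conjecture is false.
\emph{J. ACM}, 67(4), 2020.

\bibitem[FMPTW12]{FMPTW12}
S.~Fiorini, S.~Massar, S.~Pokutta, H.~R. Tiwary, and R.~de~Wolf.
Linear vs.\ semidefinite extended formulations: exponential separation and strong lower bounds.
In \emph{STOC}, 2012.

\bibitem[GLMWZ16]{GLMWZ16}
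M.~G\"o\"os, S.~Lovett, R.~Meka, T.~Watson, and D.~Zuckerman.
Rectangles are nonnegative juntas.
\emph{SIAM J. Comput.}, 45(5), 2016.

\bibitem[GP18]{GP18}
M.~G\"o\"os and T.~Pitassi.
Communication lower bounds via critical block sensitivity.
\emph{SIAM J. Comput.}, 47(5), 2018.

\bibitem[GPW18]{GPW18}
M.~G\"o\"os, T.~Pitassi, and T.~Watson.
Deterministic communication vs.\ partition number.
\emph{SIAM J. Comput.}, 47(6), 2018.

\bibitem[GPW20]{GPW20}
M.~G\"o\"os, T.~Pitassi, and T.~Watson.
Query-to-communication lifting for BPP.
\emph{SIAM J. Comput.}, 49(4), 2020.

\bibitem[KL26]{KL26}
P.~K. Kothari and A.~D. Lin.
Exponential lower bounds on semidefinite programming relaxations for CSPs.
arXiv:2612.02300, 2026.

\bibitem[Kla11]{Kla11}
H.~Klauck.
On Arthur Merlin games in communication complexity.
In \emph{CCC}, 2011.

\bibitem[KLW15]{KLW15}
J.~Kaniewski, T.~Lee, and R.~de~Wolf.
Query complexity in expectation.
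In \emph{ICALP}, 2015.

\bibitem[Kre95]{Kre95}
I.~Kremer.
\emph{Quantum communication}.
Master's thesis, Hebrew University, 1995.

\bibitem[KSV02]{KSV02}
A.~Kitaev, A.~Shen, and M.~Vyalyi.
\emph{Classical and Quantum Computation}.
American Mathematical Society, 2002.

\bibitem[LRS15]{LRS15}
J.~R. Lee, P.~Raghavendra, and D.~Steurer.
Lower bounds on the size of semidefinite programming relaxations.
In \emph{STOC}, 2015. arXiv:1411.6317.

\bibitem[MW05]{MW05}
C.~Marriott and J.~Watrous.
Quantum Arthur--Merlin games.
\emph{Computational Complexity}, 14(2), 2005.

\bibitem[NWZ09]{NWZ09}
D.~Nagaj, P.~Wocjan, and Y.~Zhang.
Fast amplification of QMA.
\emph{Quantum Information and Computation}, 9, 2009.

\bibitem[Ope26]{Ope26}
OpenAI.
Exponential PSD rank of positively shifted matching matrices.
Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem[RM99]{RM99}
R.~Raz and P.~McKenzie.
Separation of the monotone NC hierarchy.
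\emph{Combinatorica}, 19(3), 1999.

\bibitem[RS04]{RS04}
R.~Raz and A.~Shpilka.
On the power of quantum proofs.
In \emph{CCC}, 2004.

\bibitem[SdW19]{SdW19}
M.~Sinha and R.~de~Wolf.
Exponential separation between quantum communication and logarithm of approximate rank.
In \emph{FOCS}, 2019.

\bibitem[She11]{She11}
A.~A. Sherstov.
The pattern matrix method.
\emph{SIAM J. Comput.}, 40(6), 2011.

\bibitem[Yao93]{Yao93}
A.~C.-C. Yao.
Quantum circuit complexity.
In \emph{FOCS}, 1993.

\bibitem[Zha19]{Zha19}
M.~Zhandry.
How to record quantum queries, and applications to quantum indifferentiability.
In \emph{CRYPTO}, 2019.

\end{thebibliography}
\end{document}
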